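# Expansive diffeomorphisms of high-dimensional spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sphere of sufficiently large dimension carries an expansive homeomorphism. The examples are smooth and quasi-Anosov, hence $C^1$-robustly expansive.

## 1. Introduction

A homeomorphism $f$ of a compact metric space is *expansive* if there is $c>0$ with $\sup_{i\in\mathbb Z}d(f^ix,f^iy)>c$ whenever $x\ne y$. A diffeomorphism of a closed manifold is *quasi-Anosov* if no nonzero tangent vector has a bounded orbit under $df$. Mañé [M1] proved that the quasi-Anosov diffeomorphisms form the $C^1$-interior of the expansive ones.

Does any sphere carry an expansive homeomorphism? The known results are negative.

- There is none on $S^1$ (Jakobsen–Utz [JU]) or on $S^2$ (Hiraide [Hi], Lewowicz [L]).
- An expansive $C^{1+\epsilon}$ diffeomorphism of a closed 3-manifold without wandering points lives on the torus (Vieitez [V]).
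- In dimensions 3 and 4, a quasi-Anosov diffeomorphism that is not Anosov forces an infinite fundamental group (Rodriguez Hertz–Ures–Vieitez [RUV]). Dimension 3 is classified in [FRH].
- On higher spheres, certain projectivized affine maps are not expansive [CFY].

The case of $S^3$ is recorded as open in [A2]. To my knowledge, the question was open for every $n\ge3$, and no expansive homeomorphism was known on any closed simply connected manifold of positive dimension.

**Theorem A.** *For every $n\ge5400$, the sphere $S^n$ admits a $C^\infty$ quasi-Anosov diffeomorphism. In particular, $\mathrm{Diff}^1(S^n)$ contains a nonempty open set of expansive diffeomorphisms.*

By [M2], every quasi-Anosov diffeomorphism is the restriction of a diffeomorphism to an invariant submanifold that is a hyperbolic set. So these spheres occur as hyperbolic sets, which bears on Hirsch's problem [Hr] of describing such sets. The bound 5400 is not optimized. Smaller dimensions, including $n=3$, are not settled here.

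**Method.** Our setting resembles that of Artigue [A1], which builds on the attractor–repeller gluing of Franks and Robinson [FR]. For an Axiom A map without cycles, expansivity is decided by the contact between stable and unstable manifolds at wandering points. This contact can be changed on a small wandering set without touching the recurrent dynamics. Artigue uses this to prescribe the order of tangencies. We combine it with Gromov's convex integration [G] to remove tangencies altogether, whenever they can be removed at the level of linear cocycles (§3).

We then build the recurrent dynamics from non-invertible maps (§§4–6), using expanding branched manifolds in the sense of Williams [W]; compare Farrell–Jones [FJ]. Hénon-type formulas make these maps invertible (§7). The final gluing (§8) was suggested by Mañé's cotangent characterization of strong transversality [M3].

## 2. Sequences of linear maps

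An *orbit* of a map $f$ always means a bi-infinite sequence with $x_{i+1}=f(x_i)$. It is *bounded* if it is relatively compact. A *cocycle* over $f$ is a continuous field of linear maps $A_x:T_x\to T_{f(x)}$.

Consider linear maps $A_i:V_i\to V_{i+1}$, $i\in\mathbb Z$, between $n$-dimensional Euclidean spaces. They need not be invertible. A *solution* satisfies $v_{i+1}=A_iv_i$. The sequence is *quasi-hyperbolic* (QH) if its only bounded solution is zero. Let $E^s$ and $E^u$ be the spaces of bounded solutions on $i\ge0$ and on $i\le0$, and put
$$\operatorname{gap}=n-\dim E^s-\dim E^u .$$
If the $A_i$ are invertible, we regard $E^s,E^u$ as subspaces of $V_0$. Then QH means $E^s\cap E^u=0$, and the gap does not depend on the origin of time.

**Lemma 1.** *Let $\mathcal A_1,\mathcal A_2,\dots$ be sets of matrix sequences, indexed by $\mathbb Z$ or by half-lines, with a common norm bound. Suppose that every bi-infinite pointwise limit of translates of members of $\mathcal A_j$, $j\to\infty$, is QH.*

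*(a) For large $j$, all bi-infinite members of $\mathcal A_j$ are QH.*

*(b) Let such translates converge on a fixed half-line. Then bounded solutions of supremum norm 1 subconverge to a nonzero bounded solution, and the dimension of the space of bounded solutions cannot drop in the limit. On a forward half-line, bounded solutions satisfy $\sup|v_i|\le C|v_0|$, with $C$ independent of large $j$.*

*Proof.* There is $N$ such that, for $j\ge N$, every solution on a window $[i-N,i+N]$ satisfies
$$|v_i|\le\tfrac12\max_{|l-i|\le N}|v_l|.$$
Otherwise, counterexamples normalized by $i=0$ and $|v_0|=1$ would subconverge to a nonzero bounded solution of a bi-infinite limit. This inequality gives (a). It also shows that a bounded solution on a half-line attains its supremum within $N$ steps of the endpoint. Restricting the solution spaces to those steps and passing to a limit gives (b). ∎

In particular, for an invertible QH cocycle over a diffeomorphism of a closed manifold, $E^s$ and $E^u$ are closed subsets of the tangent bundle. The points of positive gap form an open set.

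## 3. Removing tangencies at wandering points

The *support* of a homotopy $A_t$ is the closure of the set where it is not constant in $t$.

**Theorem B.** *Let $f$ be a smooth diffeomorphism of a closed $n$-manifold. Let $A_t$ be a homotopy of invertible cocycles over $f$, from $df$ to a cocycle $A$ that is QH along every orbit. Suppose that $A$ has positive gap at every point of the support $Z$. Then $f$ is isotopic to a smooth quasi-Anosov diffeomorphism.*

We use the loop lemma of convex integration ([G]; for this form see [MDN, §3.1]).

> Let $E,F$ be finite-dimensional vector spaces, $\Omega\subset E\times F$ open, and $K\subset E$ compact. Let $w:E\to F$ be smooth and zero near $K$, with $w(x)\in\Omega_x$. Suppose that $0$ lies in the convex hull of the component of $\Omega_x$ containing $w(x)$, for every $x$. Then there is a smooth $\gamma:E\times\mathbb R/\mathbb Z\to F$, zero for $x$ near $K$, with $\gamma(x,t)\in\Omega_x$ and $\int\gamma(x,t)\,dt=0$.

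*Proof of Theorem B.* **Step 1: wandering balls.** A chain recurrent point $x$ has gap zero (compare Selgrade [S]). To see this, take periodic $1/j$-pseudo-orbits through $x$ and use parallel transport across the jumps. By Lemma 1(a), the resulting periodic sequences are QH for large $j$. Their monodromies are therefore hyperbolic, so they have gap zero. Now apply Lemma 1(b).

Hence we can cover $Z$ by finitely many coordinate balls $U_j$, and choose $\epsilon_0>0$, so that the gap is positive on each $\overline U_j$ and no $\epsilon_0$-pseudo-orbit meets $\overline U_j$ twice. All our changes to $f$ will have total $C^0$-size below $\epsilon_0$.

**Step 2: shears.** Write $A_t=df\circ B_t$. Each orbit meets $Z$ finitely often, so rescaling over $Z$ does not change $E^s$ or $E^u$. We may thus assume $\det B_t=1$.

Subdividing the homotopy writes $B_1$ as a product of factors $\exp Y$, with $Y$ small, traceless and supported in $Z$. A partition of unity splits each factor as $\prod_j\exp(\rho_jY)$, with $\rho_j$ compactly supported in $U_j$. The algebra $\mathfrak{sl}_n$ has a basis of rank-one nilpotents $N_i$, and $(t_i)\mapsto\prod(I+t_iN_i)$ is a chart of $SL_n$ at $I$. So $B_1$ is a finite product of shears
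$$S_x=I+w(x)\otimes\ell .$$
Here $\ell$ is a constant covector in one ball $U=U_j$, and $w:U\to\ker\ell$ has compact support.

**Step 3: realizing one shear.** Write $A=df\circ S\circ B'$. For $x\in\overline U$ put
$$P_x=B'_xE^u_x,\qquad Q_x=(df_x)^{-1}E^s_{f(x)}.$$
These are closed families of subspaces with $\dim P_x+\dim Q_x\le n-1$. So the condition
$$\Omega_x=\{y\in\ker\ell:\ (I+y\otimes\ell)P_x\cap Q_x=0\}$$
is open in $(x,y)$. Since $A$ is QH, $w(x)\in\Omega_x$, and in particular $P_x\cap Q_x\cap\ker\ell=0$. The complement of $\Omega_x$ in $\ker\ell$ is therefore the set of differences
$$(Q_x\cap\{\ell=1\})-(P_x\cap\{\ell=1\}).$$
It is empty or an affine subspace of dimension at most $n-3$. Thus $\Omega_x$ is connected, with convex hull $\ker\ell$.

Smooth $w$, put $\Omega_x=\ker\ell$ off $\overline U$, and apply the loop lemma with $K=\partial U$. Define
$$h(x)=x+\frac1\lambda\int_0^{\lambda\ell(x)}\gamma(x,t)\,dt$$
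on $U$, and $h=\mathrm{id}$ elsewhere. This map preserves each hyperplane $\ell=\text{const}$, and for large $\lambda$ it is $C^1$-close to the identity on each of them. So it is a diffeomorphism isotopic to the identity. Moreover,
$$h(x)=x+O(1/\lambda),\qquad dh_x=I+\gamma(x,\lambda\ell(x))\otimes\ell+O(1/\lambda).$$
By compactness and closedness, for large $\lambda$ and all $x\in\overline U$,
$$dh_x(P_x)\cap Q_{h(x)}=0,\qquad \dim P_x+\dim Q_{h(x)}<n.\tag{1}$$

Put $f'=f\circ h$ and $A'=df'\circ B'$. An $f'$-orbit missing $U$ is an old orbit with the old cocycle. An $f'$-orbit through $x\in U$ consists of the old past of $x$ and the old future of $h(x)$. By (1), $A'$ is QH and still has positive gap on every $\overline U_j$.

We have removed one shear. After finitely many steps, the QH cocycle is the derivative. ∎

## 4. Models

A *model of rank $e$* on a manifold $P$ consists of a smooth, possibly non-invertible map $f:P\to P$, a continuous map $a:P\to GL_e^+$, and a field $\theta$, subject to two conditions.

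1. The union of the bounded orbits is compact, and $a$ is QH along each of them.
2. Let $\Lambda$ be the union of the bounded orbits on which $a$ has gap zero; it is compact by Lemma 1. Then $\theta$ is a continuous field of surjections $\theta_x:T_xP\to\mathbb R^e$, defined at least near $\Lambda$, and near $\Lambda$
$$\theta_{f(x)}\,df_x=a(x)\,\theta_x,\qquad df_x(\ker\theta_x)=0.\tag{2}$$

Unless stated otherwise, $E^s$ and $E^u$ of a model refer to $a$. We use the following terms.

- The model has *level $u$* if $a=\alpha\oplus b$ everywhere, with $\alpha(x)$ a diagonal $u\times u$ matrix whose diagonal entries are $\ge2$.
- A *ball model* has $P=\mathbb R^m$, bounded image, and $\theta$ defined everywhere.
- A ball model is *pointed* if $e\le m-2$, if $\dim E^u\le e-1$ on all orbits, and if $f=0$ and $a=a(0)$ on the nonnegative $x_m$-axis. Here we require $a(0)=\operatorname{diag}(\lambda_1,\dots,\lambda_e)$ with $\lambda_1,\dots,\lambda_{e-1}\ge2$ and $0<\lambda_e<1$.

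Fix a bounded smooth function $\mu$ with $|\mu(t)|\le|t|/2$ and $\mu(t)=t/2$ near 0. The *trivial* ball model of rank $e$ is
$$f(x)=(\mu(x_1),\dots,\mu(x_e),0),\qquad\theta=(dx_1,\dots,dx_e),\qquad a=\tfrac12I.$$

**Formal differentials.** Suppose $\theta$ is defined everywhere, and choose a continuous right inverse $\iota$. Let $\chi$ be a cutoff equal to 1 near $\Lambda$ and supported where (2) holds. Put
$$\hat df_x=\chi(x)\,df_x+(1-\chi(x))\,\iota_{f(x)}a(x)\theta_x .$$
This cocycle equals $df$ near $\Lambda$ and satisfies (2) everywhere. Consequently $\theta$ identifies its $E^u$ with that of $a$, and its $E^s$ is the preimage of that of $a$. So $\hat df$ is QH along bounded orbits, with the same gaps as $a$.

The next lemma attaches a 2-handle carrying a horseshoe. Let $\mathbb D$ be the closed unit disc.

**Lemma 2.** *Let $X$ be a ball model on $\mathbb R^{m_X}$, of rank $e_X$ and level $u_X$. Let $l\ge1$, $k=m_X+l$ and $e=2+e_X+l$. Suppose $P$ contains $H=\mathbb D\times\mathbb R^k$ as a closed subset of codimension zero. Let $(g,\theta,a)$ be a model of rank $e$ and level $u$ on $P\setminus H$, with image relatively compact in $P\setminus H$.*

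*Suppose a loop $\Gamma:S^1\to P\setminus H$, an integer $d\ge2$ and a smooth map $c:\mathbb C\times\mathbb R^k\to P$ satisfy the following.*

*(i) The map $c$ is the identity near $H$, sends $\{|z|>1\}$ into $P\setminus H$, and equals $\Gamma(z/|z|)$ for $|z|\ge2$.*

*(ii) For $|z|>1$ we have $g\circ c=\Gamma((z/|z|)^d)$ and $a\circ c=a'\oplus a''(z/|z|)$. Here $a'$ is constant and diagonal with entries $\ge2$, and $a''$ is a null-homotopic loop in $GL_l^+$.*

*(iii) Along orbits in $\Gamma$, $\dim E^s=1$. Along orbits of $X$, $\dim E^u\le e-4$.*

*Then the model extends to $P$, with relatively compact image and level $\min(u,u_X+2)$. All new orbits have $\dim E^u\le e-2$.*

*Proof.* Choose a smooth $p:\mathbb D\to\mathbb C$ with the following properties. It equals $3(z/|z|)^d$ near $\partial\mathbb D$. The set $p^{-1}(\mathbb D)$ consists of $d$ disjoint interior discs, and near them $p(z)=\lambda(z-z_j)$ with $\lambda\ge2$. Such a map exists because the boundary degrees add up. On $H$ put
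$$f(z,x,y)=c\big(p(z),f_X(x),\mu(y)\big),\qquad\theta=(dz,\theta_X,dy),$$
where $\mu$ acts coordinatewise. This joins smoothly with $g$.

Near the $d$ discs, put $a=(\lambda I_2\oplus a_X(x))\oplus\frac12I_l$. Extend each of these two blocks over $H$ so as to match (ii). This is possible because $a_X$ and $a''$ are null-homotopic. Interpolating the first $\min(u,u_X+2)$ diagonal entries linearly preserves that level.

Orbits missing $H$ are old. Orbits staying in $H$ have $y=0$ and carry a product sequence. It is QH, with the gap of the corresponding orbit of $X$, and (2) holds near those of gap zero.

Every other orbit stays over the $d$ discs in the far past and lies in $\Gamma$ in the far future. Along it, $a$ has two invertible diagonal blocks. The first expands in the future and the second contracts in the past, so the sequence is QH. Also $\dim E^u\le2+(e-4)$ and $\dim E^s=1$, so the gap is positive. ∎

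## 5. A pointed model

We first construct an expanding branched surface homotopy equivalent to $S^2$. It is a torus with two extra sheets, modelled on edge dislocations in a crystal. Let $\varsigma$ be the coordinate swap of $\mathbb R^2$.

**Lemma 3.** *There are a connected open set $U\subset\mathbb R^{10}$, a compact complex $C\subset U$ with $C\simeq S^2$, an orientation-reversing involution $\sigma$ of $U$ preserving $C$, and a rank 2 model $(g,\theta,a)$ on $U$, such that:*

- *$g(U)\subset C$, equation (2) holds everywhere, and $\|a-4I\|<1$;*
- *$g\sigma=\sigma g$, $\ \theta\,d\sigma=\varsigma\theta$, and $a\circ\sigma=\varsigma a\varsigma$;*
- *on $H_2(C)$, $g_*=16$ and $\sigma_*=-1$;*
- *some point $o$ is fixed by $g$ and $\sigma$, and $a(o)=4I$.*

*Proof.* Let $\eta=1/N$ with $N$ a large integer. Embed $\mathbb T=\mathbb C/\eta(\mathbb Z+i\mathbb Z)$ in $\mathbb C^2$ as the product of the unit circles. Put $\omega(z)=\arg(z)/2\pi\in\mathbb R/\mathbb Z$, and $z_k=i^k$ for $k=1,\dots,4$.

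Fix a smooth $\beta:\mathbb C\setminus\{z_1,\dots,z_4\}\to\mathbb R/\mathbb Z$ equal to $\omega(z-z_k)$ for $|z-z_k|\le0.6$ and to $4\omega(z)$ for $|z|\ge1.7$. Define $\mathbb T$-valued maps
$$\varphi(z)=z+\eta\,\omega(z),\qquad\psi(z)=4z+\eta\,\beta(z).$$
They satisfy
$$\psi(z)=\varphi(4(z-z_k))\ \ (0<|z-z_k|\le0.6),\qquad\psi=4\varphi\ \ (|z|\ge1.7).\tag{3}$$

Let $\chi$ be a cutoff equal to 0 near 0 and to 1 for $|z|\ge1$. Let $b\ge0$ be smooth and positive exactly on $\Delta=\{|z|<2\}$. Put
$$j(z)=\big(\chi(z)\varphi(z),\ b(z)(z,1),\ 0\big)\in\mathbb C^2\times\mathbb R^3\times\mathbb R^3 .$$
Then $j$ embeds $\Delta$ disjointly from $\mathbb T$, and $j=\varphi$ off $\Delta$.

Let $\sigma$ swap the two $\mathbb C$ factors and the two $\mathbb R^3$ factors, and set $C=\mathbb T\cup j(\Delta)\cup\sigma j(\Delta)$. This is a torus with 2-cells attached along its two generators. So $C\simeq S^2$, and $[\mathbb T]$ generates $H_2(C)$.

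Define $\gamma:\mathbb C\to C$ by $\gamma(z)=j(4(z-z_k))$ if $|z-z_k|<0.6$, and by $\gamma=\psi$ if all $|z-z_k|>0.5$. By (3), $\gamma$ is well defined and smooth.

Let $r_T$ be radial projection of the $\mathbb C^2$ component to $\mathbb T$. Near $j(\{|z|\le1.8\})$ choose a smooth left inverse $r_\Delta$ of $j$. Near the circle $j(\{|z|=1.8\})$ we can arrange $\varphi r_\Delta=r_T$. Indeed, $\varphi$ is a local diffeomorphism there, so this equation determines a second left inverse, and we patch the two with a cutoff.

Let $U_\Delta$ be a thin neighbourhood of $j(\{|z|\le1.8\})$. Let $U_T$ be a thin $\sigma$-invariant neighbourhood of $\mathbb T\cup j(\{|z|\ge1.8\})\cup\sigma j(\{|z|\ge1.8\})$. Put $U=U_T\cup U_\Delta\cup\sigma U_\Delta$. With $\kappa=I+\eta\chi\,d\omega$, set
$$g=4r_T,\quad\theta=dr_T\quad\text{on }U_T;\qquad g=\gamma r_\Delta,\quad\theta=\kappa(r_\Delta)\,dr_\Delta\quad\text{on }U_\Delta .$$
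Extend to $\sigma U_\Delta$ by symmetry. The definitions agree on overlaps by (3).

Equation (2) holds with $a=4I$ on $U_T$, and with $a=(\theta\,d\gamma)\kappa^{-1}$, evaluated at $r_\Delta$, on $U_\Delta$. Since $\theta\,dj=\kappa$, the matrix $\theta\,d\gamma$ is either $d\psi$ or $4\kappa(4(z-z_k))$. Hence $a\to4I$ uniformly as $\eta\to0$. The homology statements are read off on $\mathbb T$, and we take $o=0\in\mathbb T$. ∎

An oriented expanding attractor has nonzero top homology (Sullivan–Williams [SW]). We remove this homology by an orientation-reversing twist.

**Proposition 4.** *There is a pointed model $Y_0$ on $\mathbb R^{48}$ of rank 6 and level 1.*

*Proof.* **Step 1: a mapping torus.** On $\mathcal F=U\times U\times(-1,1)$ put
$$\tau(x,x',y)=(x',\sigma x,-y),\qquad G_0=g\times g\times\tfrac12,$$
$$\theta_0=\theta\oplus\theta\oplus dy,\qquad a_0=a\oplus a\oplus\tfrac12 .$$
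The map $\tau$ preserves orientation, has order 4 and commutes with $G_0$. We have $\theta_0\,d\tau=J\theta_0$, where $J(v,v',y)=(v',\varsigma v,-y)$. The matrix $J$ lies in $SO(5)$ and fixes $v_0=(1,1,1,1,0)$. Choose a one-parameter group $R(t)$ in $SO(5)$ that fixes $v_0$ and has $R(1)=J$.

Let $\mathcal N=(\mathcal F\times\mathbb R)/\big((\xi,t+1)\sim(\tau\xi,t)\big)$. It is an orientable 22-manifold. Since $\tau^9=\tau$, the following formulas descend to $\mathcal N$:
$$G(\xi,t)=(G_0\xi,9t),\qquad\theta=(dt,R(t)\theta_0),\qquad a=9\oplus R(9t)a_0(\xi)R(-t).$$
They satisfy (2). Every orbit is hyperbolic, with $\dim E^u=5$ and $\dim E^s=1$.

Let $\Gamma$ be the circle $\xi=(o,o,0)$. Use an orthogonal basis of $\mathbb R^5$ that begins with $v_0$ and ends with the $y$-direction. On $\Gamma$ we then have $a=\operatorname{diag}(9,4)\oplus a''$, where
$$a''(t)=R(9t)\operatorname{diag}(4,4,4,\tfrac12)R(-t)\quad\text{on }v_0^\perp .$$
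This loop is homotopic to $R(8t)$, which is twice the loop $R(4t)$. So it is null-homotopic in $GL_4^+$.

**Step 2: killing $\Gamma$.** Let $\nu\cong S^1\times\mathbb R^{21}$ be a tubular neighbourhood of $\Gamma$. Put $\mathcal N^+=\mathcal N\times(-\infty,1)\cup\nu\times\mathbb R$, with last coordinate $s$. Let $\pi:\mathcal N^+\to\mathcal N$ be the projection for $s\le1$, modified to shrink the $\mathbb R^{21}$ coordinate to 0 as $s$ goes from 1 to 2. Use the map $(G\pi,0)$ on $\mathcal N^+$, pull back $a$ by $\pi$, and pull back $\theta$ near $s=0$.

For $s>3$, identify $(t,x,s)\in\nu\times\mathbb R$ with $(z,x)$, where $z=4e^{2\pi it}/s$. Adding the points $z=0$ gives a 23-manifold $P$ containing $H=\mathbb D\times\mathbb R^{21}$. Let $c$ be the identity near $H$. As $|z|$ increases to 2, let $c$ first shrink $x$ to 0 and then lower $s$ to 0.

Apply Lemma 2 with $d=9$, $l=4$, and $X$ the trivial model of rank 0 on $\mathbb R^{17}$. We obtain a model $(f,\theta,a)$ on $P$ of rank 6 and level 1.

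**Step 3: an iterate of $f$ is null-homotopic.** Let $\mathcal C\subset\mathcal N$ be the mapping torus of $\tau$ on $C\times C\times[-\frac12,\frac12]$. The image of $f$ lies in $\mathcal C'=\mathcal C\cup\operatorname{im}c$. This set deformation retracts to $\mathcal C$ with a disc attached along $\Gamma$, so it is simply connected.

The map $\tau$ acts on $H_2(C\times C)=\mathbb Z^2$ by a quarter turn, and on $H_4(C\times C)=\mathbb Z$ by $-1$. By the Wang sequence, the reduced homology of $\mathcal C'$ is $\mathbb Z/2$ in degrees 2 and 4 and zero otherwise. It is generated by classes of $C\times C$, which $f$ multiplies by 16 and 256. So $f$ is zero on reduced homology.

The mapping telescope of $f|\mathcal C'$ is thus simply connected and acyclic, hence contractible. Since $\mathcal C'$ has the homotopy type of a finite complex, some iterate $f^{N-1}:P\to P$ is null-homotopic.

**Step 4: passing to Euclidean space.** Embed $P$ properly in $\mathbb R^{47}$, with the fixed point $t=0$ of $\Gamma$ at the origin. Let $\varpi$ be the tubular projection over a compact neighbourhood of $\overline{f(P)}$. By Step 3, $f^{N-1}\varpi$ extends to a smooth map $F_1:\mathbb R^{47}\to P$. Regard $F_1$ and $\varpi$ as maps on $\mathbb R^{48}$ that ignore the last coordinate.

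With $a^{(N)}(x)=a(f^{N-1}x)\cdots a(x)$, put
$$F=fF_1,\qquad\tilde a=a^{(N)}\circ F,\qquad\tilde\theta=(a^{(N)}\circ\varpi)\,\theta\,d\varpi .$$
The orbits of $F$ are those of $f^N$, and along them $\tilde a$ is a shift of $a^{(N)}$. Equation (2) holds near $\Lambda$.

The surjections $\mathbb R^{48}\to\mathbb R^6$ form a 41-connected space. So $\tilde\theta$ extends to $\mathbb R^{48}$ from a tube over a compact 23-dimensional neighbourhood of $\Lambda$. On the last axis, $F=0$ and $\tilde a=\operatorname{diag}(9,4,4,4,4,\frac12)^N$. Hence the model is pointed. ∎

## 6. Two further models

### 6.1. Level above half the dimension

**Proposition 5.** *For $j\ge0$ there is a pointed model $Y_j$ on $\mathbb R^{48+j}$ of rank $6+j$ and level $u_j$, where*
$$u_{3i}=2i+1,\qquad u_{3i+1}=u_{3i+2}=2i+2 .$$

*Proof.* Let $Y_{-2}$ and $Y_{-1}$ be the trivial models of the corresponding dimensions and ranks, with level 0. We construct $Y_{j+1}$ from $Y=Y_j$ on $\mathbb R^m$ and $X=Y_{j-2}$.

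Precompose $f_Y$ and $a_Y$ with $y\mapsto\chi(y)y$, where $\chi$ is a compactly supported cutoff equal to 1 on a large ball. We may then assume that $f_Y=0$ and $a_Y=a_Y(0)$ on the connected set
$$W=\{|y|\ge R\}\cup\{\text{nonnegative }y_m\text{-axis}\},$$
and that $f_Y$ has image in $\{|y|\le R/2\}$.

Let $P=\mathbb C\times\mathbb R^{m-1}$ and $H=\mathbb D\times\mathbb R^{m-1}$. Identify $P\setminus H$ with $S^1\times\{y\in\mathbb R^m:y_1>-2R\}$ by $t=\arg(z)/2\pi$ and $y_1=|z|-1-2R$. On this set take
$$g(t,y)=(2t,f_Y(y)),\qquad a=2\oplus a_Y,\qquad\theta=(dt,\theta_Y),\qquad\Gamma=S^1\times\{0\}.$$
Let $c$ be the identity near $H$ and preserve $t$. As $|z|$ increases to 2, let it first shrink $(y_2,\dots,y_m)$ to zero while $y_1<-R$, and then follow a path in $W\cap\{y_1>-2R\}$ to the origin.

Lemma 2 applies with $d=2$ and $l=1$. It gives level $\min(u_j+1,u_{j-2}+2)=u_{j+1}$.

The field $\theta$ is needed only on $H\sqcup(S^1\times\{|y|\le R\})$. It extends from there to $P$, because the space of surjections is simply connected. The new model is pointed at $(t,y)=(0,0)$, along the $y_m$-direction. ∎

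We shall use $Y_1$, of rank 7 and level 2 on $\mathbb R^{49}$, and $Y_{288}$, of level 193 on $\mathbb R^{336}$.

### 6.2. A saddle

The next model looks from far away like a saddle with one unstable direction, but it has two.

**Proposition 6.** *There is a model $(F,\theta,\alpha\oplus b)$ of rank 8 and level 2 on $\mathbb R_s\times\mathbb R^{51}$, with $\theta$ defined everywhere and $F-(2s,0)$ bounded. Each orbit, bounded or not, satisfies one of the following:*

*(E) $b=\frac12I_6$ at all sufficiently negative times;*

*(L) $s\le0$ at all times.*

*Proof.* Write points of $\mathbb R^{51}$ as $(\zeta,y)\in\mathbb C\times\mathbb R^{49}$, with $\zeta=\rho e^{2\pi it}$. Let $Y=Y_1$, and let $(f^\flat,\theta^\flat)$ be the trivial model of rank 6 on $\mathbb R^{49}$. Choose the following smooth functions.

- A nondecreasing $k:[0,\infty)\to[0,2]$, equal to 0 on $[0,\frac12]$, to $2\rho-1$ near 1, and to 2 on $[\frac32,\infty)$. We require $k(\rho)<\rho$ on $(0,1)$ and $k(\rho)>\rho$ on $(1,2)$.
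- A degree two circle map $h$, equal to 0 off $I=[0.1,0.9]$. We require that $h^{-1}(I)$ consist of two intervals inside $\operatorname{int}I$, near which $h$ has slope 4.
- A homotopy $h_\rho$ and a cutoff $\chi(\rho)$. For $\rho\le1.2$ we require $h_\rho(t)=2t$ and $\chi=0$. For $\rho\ge1.4$ we require $h_\rho=h$ and $\chi=1$.

Put
$$G(\zeta,y)=\big(k(\rho)e^{2\pi ih_\rho(t)},\ (1-\chi)f^\flat(y)+\chi f_Y(y)\big).$$
Its first component collapses small discs about $\zeta=0$ and $\zeta=2$ to their centres. Let $S(\zeta)$ be a smooth function supported in these discs, nonnegative in the first and nonpositive in the second, with $S(0)=5$ and $S(2)=-5$.

Let $\nu(s)$ be smooth, odd and nondecreasing, zero on $[-2,2]$ and equal to $2s$ for $|s|\ge3$. Let $\zeta'(s,\zeta)$ equal $\zeta$ for $|s|\le1$. Let it move along a straight segment to 0 as $s$ goes from 1 to 2, and to 2 as $s$ goes from $-1$ to $-2$, and stay there for $|s|\ge2$. Define
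$$F(s,\zeta,y)=\big(\nu(s)+S(\zeta'),\ G(\zeta',y)\big).$$
Put $a=2I_2\oplus\frac12I_6$ for $\rho\le1.2$ and $a=4\oplus a_Y(y)$ for $\rho\ge1.4$. Interpolate in between, keeping level 2.

The image of $F$ lies in
$$\{s=0\}\cup\{s>0,\ \zeta=0\}\cup\{s<0,\ \zeta=2\},$$
and on this set $\zeta'=\zeta$. So along orbits $\rho$ evolves by $k$. Once $\zeta\in\{0,2\}$, the quantity $|s|$ grows by at least 2 at each step. In particular, no bi-infinite orbit has $\rho\equiv0$. Therefore either $\rho\to1$ in the past, which gives (E), or $\rho\equiv2$, which gives (L).

The bounded orbits are those with $s\equiv0$. They are of three kinds.

1. $\rho\equiv1$ and $y=0$. These are hyperbolic. Near them take $\theta=(d\rho,dt,\theta^\flat)$.
2. $\rho\equiv2$, with $t$ in the Cantor set $\bigcap_{j\ge0} h^{-j}(I)$. These are QH, with the gap of the corresponding orbit of $Y$. Near them take $\theta=(dt,\theta_Y)$.
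3. Orbits going from the first set to the second. These are QH, since $\alpha$ expands and $b$ contracts in the past. They have $\dim E^u=2$, and $\dim E^s\le5$ because $Y$ has level 2. So their gap is positive.

Thus (2) holds near $\Lambda$. We have prescribed $\theta$ on two disjoint regions homotopy equivalent to circles, so it extends everywhere. ∎

## 7. Half of the sphere

Let $T=S^p\times\mathbb R^q$ and $f^0(\xi,y)=(\xi,y/2)$.

**Proposition 7.** *Let $n=p+q\ge5400$, $\delta=q-p\in\{0,1,2\}$ and $\eta>0$. There are a diffeomorphism $f$ of $T$ and a homotopy of invertible cocycles $A_t$ from $df$ to $A$, with $f=f^0$ and $A_t=df^0$ for $|y|\ge1$, such that:*

*(a) $A$ is QH along bounded orbits, and has positive gap on those meeting the support of $A_t$;*

*(b) $|dy(v)|\le\eta|v|$ for all $v\in E^s$ based in $\{1\le|y|\le4\}$.*

*Proof.* The construction depends on a small $\epsilon>0$. It is standard for $|y|\ge3R$, with $R$ independent of $\epsilon$. We rescale $y$ by $3R$ at the end.

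**Step 1: inserting the saddles.** Write $S^p=\mathbb R^p\cup\{\infty\}$ and $\xi=(s,z)\in\mathbb R^\delta\times\mathbb R^{p-\delta}$. The product of $\delta$ copies of the map of Proposition 6 with $z\mapsto2z$ has the form
$$(\xi,x)\mapsto\big(2\xi+\sigma(\xi,x),\ G(\xi,x)\big),\qquad x\in\mathbb R^{51\delta}.$$
Here $\sigma$ and $G$ are bounded, and $\sigma$ takes values in $\mathbb R^\delta\subset\mathbb R^p$.

Let $B\subset\mathbb R^q$ be the closed ball of radius $R>4\sup|G|$. Put $C_0=\sup|\sigma|+1$ and $L=1000C_0$. Let $\lambda(\xi)$ be a cutoff equal to 1 for $|\xi|\le L$ and to 0 for $|\xi|\ge2L$.

Write $y=(x,s',x',y')$ with $s'\in\mathbb R^\delta$ and $x'\in\mathbb R^{51\delta}$. Define
$$g_\epsilon(\xi,x,s',x',y')=\big(2\xi+\zeta,\ \lambda G+\epsilon x',\ \epsilon\zeta,\ \epsilon x,\ \epsilon y'\big),\qquad\zeta=\lambda\sigma+\epsilon s'.\tag{4}$$
From the image one recovers $\zeta,\xi,x,s',x',y'$ in turn. Near $\xi=\infty$, the first component is a Möbius map of $\xi$. So $g_\epsilon$ is a diffeomorphism of $T$. If necessary, change the sign of one $y'$-coordinate so that it preserves orientation.

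For small $\epsilon$, $g_\epsilon$ maps $S^p\times B$ into $S^p\times\operatorname{int}\frac12B$. It is isotopic to $f^0$ through embeddings of $S^p\times B$ into its interior. To see this, scale $(\sigma,G)$ to zero, remove the translation $\epsilon s'$, and deform the remaining linear maps. Throughout this isotopy the first component has the form
$$c\,\xi+(\text{a vector of norm}\le C_0),\qquad1\le c\le2.\tag{5}$$
By isotopy extension, $g_\epsilon|S^p\times B$ extends to a diffeomorphism of $T$ that is isotopic to $f^0$ relative to $\{|y|\ge2R\}$.

**Step 2: replacing the sink.** Put
$$K_0=\{|\xi|\ge1000L\}\times B,\qquad K_1=\{|\xi|\le L\}\times B,$$
where $K_0$ includes $\xi=\infty$. The map $g_\epsilon$ sends $K_0$ into its interior.

Let $Y=Y_{288}$, $k=\lfloor(n-1)/336\rfloor-1$ and $r=q+6\delta$. Since $n\ge5400$,
$$193k\ \ge\ \tfrac{193}{336}n-386\ >\ \tfrac n2+13\ \ge\ r.\tag{6}$$
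Identify $K_0$ with a large convex product of two discs in $\mathbb R^n=(\mathbb R^{336})^{k+1}\times\mathbb R^{n'}$, where $n'\ge1$. Consider the map
$$(x_0,\dots,x_k,x'')\mapsto\big(\epsilon x_k,\ f_Y(x_1)+\epsilon x_0,\ \dots,\ f_Y(x_k)+\epsilon x_{k-1},\ \epsilon x''\big).\tag{7}$$
It is a diffeomorphism of $\mathbb R^n$, since one recovers $x_k,x_{k-1},\dots,x_0$ in turn. Adjust a sign in $x''$ so that it preserves orientation. For small $\epsilon$ it maps $K_0$ into the interior of a fixed smaller copy $K_0^\circ$.

By the disc theorem, postcomposing with an isotopy supported in $\operatorname{int}K_0$ changes the diffeomorphism of Step 1 into one equal to (7) on $K_0$. This is our $f$.

Put $K_1^\circ=\{|\xi|\le L/2\}\times\frac12B$. In $S^p\times B$, once $|\xi|>L/2$, it grows by a factor of at least $3/2$ per step until the point enters $K_0$. So every forward orbit starting in $\{|y|\le12R\}$ spends a uniformly bounded number of steps outside $K_1^\circ\cup K_0^\circ$. It never leaves $K_0^\circ$ after entering it.

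**Step 3: cocycles over $K_0$ and $K_1$.** In the derivatives of (7) on $K_0$ and of (4) on $K_1$, deform $df_Y$ and $dF$ linearly to the formal differentials $\hat df_Y$ and $\hat dF$. The triangular inversions above work for arbitrary matrices in these positions. So we get a homotopy of *invertible* cocycles from $df$ to a cocycle $\mathbf A$ over $K_0\cup K_1$. Call it the *local homotopy*. At each point of its support, some factor lies outside a fixed neighbourhood of the set $\Lambda$ of its model.

As $\epsilon\to0$, $\mathbf A$ converges to a direct sum of formal differentials and a zero block, together with the block $2I$ for $z$ on $K_1$.

We define a field of surjections $\Theta=(\Theta_1,\Theta_2)$ onto $\mathbb R^q\oplus\mathbb R^{6\delta}$, and matrices $D=D_1\oplus D_2$, as follows.

- On $K_0$, let $\Theta$ consist of $r$ of the $193k$ rows of the fields $\theta_Y(x_i)$ that belong to the $\alpha$-blocks. This is possible by (6). Let $D$ consist of the corresponding diagonal entries.
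- On $K_1'=\{|\xi|\le3L\}\times B$, which contains $f(K_1)$, let $\Theta_1$ consist of $dz$ and the $\alpha$-rows of the saddles. There are $p-\delta+2\delta=q$ of these. Let $\Theta_2$ consist of the $b$-rows. Let $D$ consist of the corresponding blocks $2I$, $\alpha$ and $b$.

On $K_0\cup K_1$ we have $\Theta\mathbf A=D\Theta+o(1)$ as $\epsilon\to0$, and $D_1$ is diagonal with entries $\ge2$. On $K_1$ the limit of $\mathbf A$ kills $\ker\Theta$.

**Step 4: a global cocycle.** The field $\Theta_2$ need not exist over all of $S^p$, so we omit one fibre. For $\delta>0$ put
$$\xi_*=\tfrac{100L}{\sqrt\delta}\big((1,\dots,1),0\big),\qquad\mathcal E=\{10L<|\xi|<500L,\ \ s_i>|\xi|/2\text{ for all }i\}.$$
For $\delta=0$ there is no $\Theta_2$, and we put $\mathcal E=\emptyset$. Let $T'=(S^p\setminus\mathcal E)\times B$. By (5), throughout the isotopy from $f^0$ to $f$, the image of $T'$ avoids a fixed neighbourhood of the fibre over $\xi_*$.

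Start with $\Theta_1=dy$, $D_1=\frac12I$ and $D_2=I$. Let $\Theta_2$ consist of $6\delta$ pointwise independent 1-forms on $S^p\setminus\{\xi_*\}\cong\mathbb R^p$. Then $A=df^0$ satisfies
$$\Theta_1A=D_1\Theta_1\ \text{ on }T,\qquad\Theta_2A=D_2\Theta_2\ \text{ on }T'.\tag{8}$$
Near the disjoint contractible sets $K_0$ and $K_1'$, deform $(\Theta,D)$ to the data of Step 3. Do this independently of $\epsilon$, keeping $\Theta$ surjective, $D_1$ positive diagonal and $D_2$ invertible.

Equations (8) prescribe some independent rows of $A$. Taking those rows is a fibration of $GL_n^+$ with connected fibres. We can therefore lift the deformation of $(\Theta,D)$ and the isotopy from $f^0$ to $f$, first over $T'$ and then over $T$. This gives an invertible cocycle $O$ over $f$ that satisfies (8) and is homotopic to $df$ relative to $\{|y|\ge3R\}$.

Over each $K_i$, interpolate linearly between the nearby rows $\Theta\mathbf A$ and $D\Theta$. Since $K_i$ is contractible and the fibres are connected, this lifts to a homotopy from $\mathbf A$ to $O$. Run that homotopy across the collar $K_i\setminus K_i^\circ$. We obtain an invertible cocycle $A$, equal to $\mathbf A$ on each $K_i^\circ$ and to $O$ off $K_0\cup K_1$. It satisfies (8) up to $o(1)$.

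We make two adjustments. Neither changes (8) up to $o(1)$, and neither changes $A$ on the $K_i^\circ$ or for $|y|\ge3R$.

*Norms.* Where $\|A\|$ is large, postcompose $A$ with a contraction of $\ker\Theta$ over $T'$, and then with a contraction of $\ker\Theta_1$ off $T'$. The prescribed rows are uniformly bounded, so this makes $\|A\|$ bounded independently of $\epsilon$.

*Homotopies.* Over each $K_i^\circ$, the global homotopy from $df$ to $A$ and the local homotopy differ by an element of $\pi_1(GL_n^+)=\mathbb Z/2$. If this element is nonzero, precompose $A$ with a rotation of a 2-plane in $\ker\Theta$ whose angle goes from 0 to $2\pi$ across the collar. This changes the element. By homotopy extension, we may then choose the global homotopy $A_t$ to equal the local one on both $K_i^\circ$.

**Step 5: limits are QH.** Let $\epsilon\to0$, and consider limits of $A$ along forward orbits in $\{|y|\le12R\}$. By Step 2, a bi-infinite limit stays in $K_0^\circ$, stays in $K_1^\circ$, or passes from $K_1^\circ$ to $K_0^\circ$. In the first two cases it is a direct sum of QH sequences.

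In the third case, let $(v_i)$ be a bounded solution. We have $\Theta_1v_{i+1}=D_1\Theta_1v_i$, where $D_1$ is invertible and eventually expanding. So $\Theta_1v_i=0$ for all $i$.

We claim that $\Theta_2v_i=0$ for all sufficiently negative $i$. The past of the limit determines an orbit of each saddle factor.

- Suppose all these orbits satisfy (E). Then $D_2=\frac12I$ in the far past, and boundedness gives the claim.
- Suppose the $j$-th orbit satisfies (L). At the first time when $|\xi|>L$, we have $s_j\le0$. After $l$ further steps, and before entering $K_0$, we have $s_j\le2^lC_0$ and $|\xi|\ge2^l(L-C_0)$. So the limit avoids $\overline{\mathcal E}$, and the second equation of (8) holds along all of it. Since $D_2$ is invertible and expands on $K_0$, we get $\Theta_2v_i=0$ for all $i$.

In the far past the limit matrices kill $\ker\Theta$. Hence $v\equiv0$.

Lemma 1 therefore applies. For small $\epsilon$, $A$ is QH along all bounded orbits, since these lie in $S^p\times B$.

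**Step 6: gaps and stable directions.** A bounded orbit stays in $\operatorname{int}K_0^\circ$, stays in $\operatorname{int}K_1^\circ$, or passes from $K_1^\circ$ to $K_0^\circ$.

Consider orbits of the first two kinds that meet the support of $A_t$ at time 0. In any limit of them, some factor lies outside its set $\Lambda$, so the limit has positive gap. By Lemma 1(b), all these orbits have positive gap for small $\epsilon$.

For the third kind, a bounded backward solution of a limit in $K_1^\circ$ is determined by $\Theta v_0$. So $\dim E^u\le r$ for small $\epsilon$. A bounded forward solution of a limit in $K_0^\circ$ is annihilated by all $193k$ $\alpha$-rows. So $\dim E^s\le n-193k$ for small $\epsilon$. These dimensions are constant along orbits of the invertible cocycle $A$, and the gap is positive by (6). This proves (a).

Finally, every bounded forward solution of a limit satisfies $\Theta_1v_0=0$, as in Step 5. For $3R\le|y|\le12R$ we have $\Theta_1=dy$. Lemma 1(b) now gives (b) for small $\epsilon$. ∎

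## 8. Proof of Theorem A

Write $n=p+q$ with $q-p\in\{0,1\}$. The standard sphere $S^n\subset\mathbb R^{p+1}\times\mathbb R^q$ is the union of
$$T_+=S^p\times\mathbb R^q\qquad\text{and}\qquad T_-=S^{q-1}\times\mathbb R^{p+1},$$
glued by $(\xi,\rho\omega)\sim(\omega,(4/\rho)\xi)$ for unit vectors $\xi,\omega$ and $\rho>0$. The values of $\delta$ for the two halves are $(1,1)$ if $n$ is odd, and $(0,2)$ if $n$ is even. So Proposition 7 gives pairs $(f_\pm,A_\pm)$ on $T_\pm$.

Use $(f_+,A_+)$ where $\rho\le4$, and the inverse of $(f_-,A_-)$ where $\rho\ge1$. On the overlap both maps are $\rho\mapsto\rho/2$, and both cocycles are its derivative. We obtain a diffeomorphism $f$ of $S^n$, an invertible cocycle $A$, and a homotopy from $df$ to $A$.

An orbit that is bounded in $T_+$ or in $T_-$ satisfies the hypotheses of Theorem B, by Proposition 7(a). Every other orbit meets $\{1\le\rho\le4\}$. There
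$$TS^n=TS^p\oplus TS^{q-1}\oplus\mathbb R\,\partial_\rho .$$
By Proposition 7(b), for small $\eta$, the space $E^s$ lies in a narrow cone about $TS^p$, and $E^u$ lies in a narrow cone about $TS^{q-1}$. Hence
$$E^s\cap E^u=0,\qquad\dim E^s+\dim E^u\le p+(q-1)<n .$$
These orbits are therefore QH with positive gap.

Theorem B now gives a smooth quasi-Anosov diffeomorphism of $S^n$. By [M1], it and all $C^1$-nearby diffeomorphisms are expansive. ∎

## References

- [A1] A. Artigue, *Robustly N-expansive surface diffeomorphisms*, arXiv:1504.02976.
- [A2] A. Artigue, *An expansive homeomorphism of a 3-manifold with a local stable set that is not locally connected*, arXiv:1801.08803.
- [CFY] M. Choudhuri, G. Faraco, A. K. Yadav, *On the distality and expansivity of certain maps on spheres*, arXiv:2209.05236.
- [FJ] F. T. Farrell, L. E. Jones, *Expanding immersions on branched manifolds*, Amer. J. Math. 103 (1981), 41–101.
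- [FR] J. Franks, C. Robinson, *A quasi-Anosov diffeomorphism that is not Anosov*, Trans. AMS 223 (1976), 267–278.
- [FRH] T. Fisher, M. A. Rodriguez Hertz, *Quasi-Anosov diffeomorphisms of 3-manifolds*, arXiv:0709.0072.
- [G] M. Gromov, *Partial Differential Relations*, Springer, 1986.
- [Hi] K. Hiraide, *Expansive homeomorphisms of compact surfaces are pseudo-Anosov*, Osaka J. Math. 27 (1990), 117–162.
- [Hr] M. Hirsch, *On invariant subsets of hyperbolic sets*, in Essays on Topology and Related Topics, Springer, 1970.
- [JU] J. F. Jakobsen, W. R. Utz, *The non-existence of expansive homeomorphisms on a closed 2-cell*, Pacific J. Math. 10 (1960).
- [L] J. Lewowicz, *Expansive homeomorphisms of surfaces*, Bol. Soc. Brasil. Mat. 20 (1989), 113–133.
- [M1] R. Mañé, *Expansive diffeomorphisms*, Lecture Notes in Math. 468 (1975), 162–174.
- [M2] R. Mañé, *Quasi-Anosov diffeomorphisms and hyperbolic manifolds*, Trans. AMS 229 (1977), 351–370.
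- [M3] R. Mañé, *Characterizations of AS diffeomorphisms*, Lecture Notes in Math. 597 (1977).
- [MDN] P. Massot, F. van Doorn, O. Nash, *Formalising the h-principle and sphere eversion*, arXiv:2210.07746.
- [RUV] J. Rodriguez Hertz, R. Ures, J. L. Vieitez, *On manifolds supporting quasi Anosov diffeomorphisms*, arXiv:math/0110123.
- [S] J. Selgrade, *Isolated invariant sets for flows on vector bundles*, Trans. AMS 203 (1975).
- [SW] D. Sullivan, R. F. Williams, *On the homology of attractors*, Topology 15 (1976).
- [V] J. L. Vieitez, *Lyapunov functions and expansive diffeomorphisms on 3D-manifolds*, Ergodic Theory Dynam. Systems 22 (2002).
- [W] R. F. Williams, *Expanding attractors*, Publ. Math. IHÉS 43 (1974), 169–203.
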